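\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathcal T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\SB}{\mathrm{SB}}

\begin{document}

\title{Rigidity of magnetic fields with few closed orbits of low energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A slow charge in a magnetic field gyrates with frequencies given by the eigenvalues of the Lorentz force. We prove that the number of closed orbits on an energy level tends to infinity as the energy tends to zero, unless these frequencies satisfy a strong topological finiteness condition. No genericity, non-degeneracy or resonance hypothesis is made. For instance, a field of constant strength has unboundedly many closed orbits as soon as one of its frequencies is non-constant. As a consequence we obtain, for every metric, the bound conjectured by Ginzburg and Kerman: for a symplectic magnetic field on $M^{2n}$, each non-degenerate low level carries at least $n$ times as many closed orbits as the sum of the Betti numbers of $M$. The results hold near any Morse--Bott minimum of a Hamiltonian.
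\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $m$, with a Riemannian metric $g$ and a closed two-form $\sigma$. A charge in the magnetic field $\sigma$ moves according to the Hamiltonian $H=\frac12|p|^2$ and the twisted symplectic form $d\lambda+\pi^*\sigma$ on $T^*M$. Closed orbits of prescribed period can be found by Floer homology \cite{FMP}. Here we prescribe the energy, and ask how many closed orbits there are when it is small.

We allow a more general setting. Let $(W,\omega)$ be a symplectic manifold, and let the smooth function $H$ have a Morse--Bott minimum $H=0$ along $M\subset W$. We work in a small neighborhood of $M$, with the convention $-dH=\omega(X_H,\cdot)$. Write $N(\eps,T)$ for the number of prime closed orbits of period at most $T$ on the level $H=\eps^2$. For fixed $T$ and small $\eps$ these orbits are short, hence contractible. The basic existence result for magnetic flows is the following.

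\begin{thm}
\emph{[Ginzburg--G\"urel \cite{GG1}, Usher \cite{Us}, Assenza \cite{As}, Assenza--Benedetti--Macarini \cite{ABM}].} If $\sigma\ne0$, there exist $\eps_0,T_0>0$ such that $N(\eps,T_0)\ge1$ for all $\eps<\eps_0$.
\end{thm}

Lower bounds beyond one are known when $M$ is a point (Weinstein \cite{We}, Moser \cite{Mo}), and for non-vanishing fields on surfaces (Arnold \cite{Ar}, Ginzburg \cite{Gi}). In higher dimensions, Ginzburg and Kerman \cite{GK} treated metrics compatible with a symplectic $\sigma$. Kerman \cite{Ke} treated symplectic minima at which the integer resonances between the frequencies are the same at every point of $M$. In general resonances appear and disappear along $M$. It then becomes hard to tell new orbits from iterates of old ones, and \cite{GG1} singles this out as the obstacle to counting. Our main result shows that the resonances can themselves be used to produce orbits.

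\begin{thmA}
At least one of the following holds.
\begin{enumerate}
\item[(i)] For every $r$ there exist $\eps_0,T_0>0$ such that $N(\eps,T_0)\ge r$ for all $\eps<\eps_0$.
\item[(ii)] The frequency map of $H$ is finitely determined.
\end{enumerate}
\end{thmA}

Two terms need to be defined. The linearization of $X_H$ at $x\in M$ induces an endomorphism $L_x$ of $T_xW/T_xM$, which is skew for the Hessian of $H$. Its eigenvalues are $\pm2\pi i\,b_j(x)$, where
\[
0\le b_1(x)\le\dots\le b_\ell(x),
\]
together with an extra $0$ if the codimension of $M$ is odd. The \textbf{frequency map} is the continuous map $b=(b_1,\dots,b_\ell):M\to\R^\ell$. For a magnetic flow, $L$ is the Lorentz force up to sign, and the number of positive frequencies is half the rank of $\sigma$. We order $\R^\ell$ componentwise and put $M_\gamma:=\{x\in M: b(x)\ge\gamma\}$.

\begin{defn}
The frequency map is \textbf{finitely determined} if there is a finite set $\Sigma\subset b(M)$ with the following property. Suppose that $\gamma\le\gamma'$, that $\gamma$ has a positive entry, and that every $\beta\in\Sigma$ with $\beta\ge\gamma$ also satisfies $\beta\ge\gamma'$. Then restriction is an isomorphism of \v Cech cohomology groups
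\[
H^*(M_\gamma;\Q)\to H^*(M_{\gamma'};\Q).
\]
\end{defn}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item For a single frequency, (ii) says that $b_1$ has finitely many positive homological critical values, which is a mild condition. For several frequencies it is very restrictive. The spaces $H^*(M_\gamma)$ form a multiparameter persistence module \cite{CZo}. Such a module typically changes along curved hypersurfaces, and (ii) allows it to change only at finitely many corners.
\item The second alternative cannot be dropped. Let $M$ be symplectic, $W=M\times\mathbb C^n$ and $H=\varphi(x)\sum_j\pi\beta_j|z_j|^2$, with $\varphi$ a positive Morse function and the $\beta_j>0$ rationally independent. For fixed large $T$ and small $\eps$, the closed orbits of period at most $T$ lie over the critical points of $\varphi$. They are non-degenerate, and $N(\eps,T)=n\cdot\#\mathrm{Crit}(\varphi)$.
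\end{enumerate}

Theorem A has consequences that can be checked directly on the metric and the field.

\begin{corB}
Suppose that alternative \emph{(i)} fails. Then $b(M)$ has only finitely many maximal elements. If $b(x)$ is one of them, then all the frequencies have a local maximum at $x$. In particular, a magnetic flow with non-constant frequency map satisfies \emph{(i)} in each of the following cases:
\begin{enumerate}
\item[(a)] the field has constant strength, that is, $|\sigma|_g$ is constant;
\item[(b)] $\sigma$ is symplectic, and its volume form is a constant multiple of that of $g$.
\end{enumerate}
\end{corB}

As an example, take $\sigma=dx_1\wedge dy_1+dx_2\wedge dy_2$ on the four-torus and
\[
g=e^{\varphi}(dx_1^2+dy_1^2)+e^{-\varphi}(dx_2^2+dy_2^2).
\]
For every non-constant smooth $\varphi$, however degenerate, the number of closed orbits tends to infinity as the energy tends to zero.

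The proof of Theorem A also gives enough control in case (ii) to count orbits. A closed orbit, possibly iterated, is \textbf{non-degenerate} if its linearized return map on the energy level does not have $1$ as an eigenvalue. Let $\SB(M)$ be the sum of the rational Betti numbers of $M$.

\begin{thmC}
\emph{(The Ginzburg--Kerman bound)} Assume that at least $n\ge1$ frequencies are positive at every point of $M$. Then there exist $\eps_0,T_0>0$ with the following property. If $\eps<\eps_0$ and the closed orbits of period at most $T_0$ on $H=\eps^2$ are non-degenerate, then
\[
N(\eps,T_0)\ge n\,\SB(M).
\]
\end{thmC}

The hypothesis holds for every magnetic field of rank at least $2n$ everywhere. For a symplectic field on $M^{2n}$ and a compatible metric, Ginzburg and Kerman \cite{GK} proved the bound $\SB(M)$ and conjectured $n\,\SB(M)$. Theorem C gives the latter for all metrics. By Remark 2 it is sharp in the general setting. Since $\SB(M)$ exceeds the rational cup-length $\mathrm{CL}(M)$, it also confirms for non-degenerate levels the bound $n(\mathrm{CL}(M)+1)$ suggested in \cite{Ke}.

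Ginzburg and G\"urel \cite{GG1,GG2} have asked whether a \emph{fixed} low level carries infinitely many closed orbits. We do not answer this question: the orbits in Theorem A have bounded period, and their number is only shown to be unbounded as $\eps\to0$.

The proof of Theorem A assumes that (i) fails and has three stages.
\begin{enumerate}
\item The Morse index of a high iterate is essentially proportional to the total frequency $f:=b_1+\dots+b_\ell$. Hence the action functional has cohomology only in a few narrow ranges of degrees.
\item The linearized problem has a torus symmetry, with one circle for each Fourier mode. Localizing with respect to this torus, we show that the topology of the sets $M_\gamma$ is concentrated on finitely many levels of $f$.
\item The nonlinear problem retains only the rotation of loops. Its subgroup $\Z_2$ lets us compare a period with its double, and this confines the topology to finitely many points on each level.
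\end{enumerate}
The reduction to finite dimensions follows Conley--Zehnder \cite{CZ}, with a dual variable in the manner of Clarke \cite{Cl}. Simultaneous recurrence of iterates is used as in Long--Zhu \cite{LZ}. Comparing iterates by Smith theory is an idea from work of Seidel \cite{Se}, Shelukhin \cite{Sh} and \c Cineli--Ginzburg--G\"urel \cite{CGG}.

\section{Constructing the groups $K_\beta$}

\subsection{Preliminaries}

We use Alexander--Spanier cohomology, with coefficients in $\Z_2$ or $\Q$ unless stated otherwise. Compact supports are indicated by $H_c^*$, and the Borel version for a group $G$ by $H^*_{c,G}$. A space is \textbf{acyclic} if $H_c^*=0$. Its groups $H^*_{c,G}$ then vanish too. If $Y$ is a space over $M$ and $D\subset M$ is locally closed, $Y|D$ denotes the part over $D$. Besides the exact sequence of an open set and its complement, we need the following standard facts \cite{Br}.
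\begin{itemize}
\item[\textbf{(C1)}] The cohomology of the intersection of a decreasing sequence of compact pairs is the direct limit of their cohomologies.
\item[\textbf{(C2)}] A map of locally compact spaces has a Leray spectral sequence for $H_c^*$, whose stalks are the groups $H_c^*$ of the fibres. A class on a fibre extends over a compact neighborhood of its base point. If all fibres are acyclic, so is the total space. A proper map with contractible fibres induces an isomorphism.
\item[\textbf{(C3)}] If a compact pair in $M$ lies in the interior of another one, then restriction factors through the cohomology of a finite polyhedral pair.
\end{itemize}

Let $E$ be the complexified normal bundle of $M$, with the metric given by the Hessian of $H$. The endomorphism $B:=L/2\pi i$ of $E$ is Hermitian, and its non-zero eigenvalues are the non-zero $\pm b_j$. Let $V:=E^{\oplus K}$. We call the $k$th summand the $k$th \textbf{mode}, and let $S^1$ act on it with weight $k$. The integer $K$ is always taken large compared with the times under consideration; increasing it further changes none of the cohomology groups below. For $v\in V$ and $0<T<T'$ put
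\[
p(v):=\sum_kk|v_k|^2,\qquad q(v):=\sum_k\langle Bv_k,v_k\rangle,
\]
\[
C_T:=\{p\le Tq\},\qquad Z_T:=C_T\cap\{|v|=1\},\qquad Y(T,T'):=Z_{T'}\setminus Z_T .
\]
Thus $C_T\setminus M\cong Z_T\times\R$ and $C_{T'}\setminus C_T\cong Y(T,T')\times\R$.

For $S\subset\{1,\dots,K\}$, let $C_T^S$ be the part of $C_T$ on which all modes outside $S$ vanish, and set
\[
\nu^S(x,T):=\#\{(j,k):k\in S,\ k\le Tb_j(x)\}.
\]
We omit $S$ when it consists of all modes. Then
\[
\nu(x,T)=\sum_j\lfloor Tb_j(x)\rfloor\in[Tf(x)-\ell,\,Tf(x)].
\]

\begin{lem}\label{fibres}
\textbf{\emph{(The fibres)}}
If $\nu^S(\cdot,T)$ is constant on $D$, then $C_T^S|D$ properly deformation retracts onto a complex vector bundle of that rank, namely the sum of the non-positive eigenspaces of $p-Tq$. Likewise $Z_T|D$ retracts onto a sphere bundle. If $\nu_1\le\nu^S(\cdot,T)\le\nu_2$ on $D$, then $H_c^d(C^S_T|D)=0$ unless $2\nu_1\le d\le2\nu_2+m$.
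\end{lem}
\begin{proof}
The contribution of each mode to $\nu^S$ is upper semicontinuous. If the sum is constant, each contribution is therefore locally constant, and the spectral projections are continuous. The retraction scales the positive component to zero. The last statement follows from (C2).
\end{proof}

\subsection{The action functional}

On the open set $\{q>0\}$ of the unit sphere bundle of $V$, let $F_0:=p/q$. Its sublevel sets are the compact sets $Z_T$. The next statement is proved in the Appendix.

\begin{prop}\label{reduction}
\textbf{\emph{(Reduction to finite dimensions)}}
Fix $T_*>0$ and take $K$ large. For small $\eps$ there are smooth $S^1$-invariant functions $F_\eps$ on $\{F_0<T_*\}$, converging uniformly in $C^2$ to $F_0$ as $\eps\to0$, with the following properties.
\begin{enumerate}
\item The critical circles of $F_\eps$ correspond injectively to closed orbits, possibly iterated, on $H=\eps^2$.
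\item The orbit of a critical point $v$ has period $F_0(v)+o(1)$, and lies within $o(1)$ of the base point of $v$.
\item If the orbit is a double cover, then $v$ is fixed by $\Z_2\subset S^1$. If the orbit is non-degenerate, so is the critical circle.
\end{enumerate}
\end{prop}

From now on we assume that alternative (i) of Theorem A fails. This means:
\begin{itemize}
\item[\textbf{(F)}] There is a sequence $\eps_\mu\to0$ such that $N(\eps_\mu,\mu)$ is bounded.
\end{itemize}
Pass to a subsequence along which the periods of these orbits converge in $[0,\infty]$. They are bounded away from zero \cite{Yo}. Suppose that $r$ of them have finite limits $T_1,\dots,T_r$. We may assume that the corresponding orbits shrink to points $x_1,\dots,x_r\in M$. The periods of all other prime orbits tend to infinity. Set
\[
\Lambda:=\{kT_i:k\ge1\},\qquad\T:=\{f(x_i)\}\setminus\{0\},\qquad\Theta:=\{1/T_i,\ b_j(x_i)\}.
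\]
The symbol $O(1)$ denotes a quantity bounded independently of the large times $T$ and $A$ below.

\begin{lem}\label{windows}
\textbf{\emph{(Windows of periods)}}
Let $T<T'$ lie outside $\Lambda$, let $\kappa>0$ be small, and let $F=F_{\eps_\mu}$ with $\mu$ large.
\begin{enumerate}
\item The inclusion $(\{F\le T'-\kappa\},\{F\le T-\kappa\})\subset(Z_{T'},Z_T)$ induces isomorphisms in ordinary and equivariant cohomology, also on the $\Z_2$-fixed sets.
\item Between these two levels, $F$ has at most one critical circle for each pair $(i,k)$ with $T<kT_i<T'$, and no others. Such a circle occurs only if $f(x_i)>0$.
\item Near this circle, the critical points of a $C^2$-small Morse perturbation of $F$ have index $2kT_if(x_i)+O(1)$. Hence $H_c^*(Y(T,T'))$ is concentrated in these degrees.
\end{enumerate}
\end{lem}
\begin{proof}
By Proposition \ref{reduction}, the critical values of $F_{\eps_\mu}$ accumulate only on $\Lambda$. So none lies within $2\kappa$ of $T$. For large $\mu$ and $|t-T|\le\kappa$, the sets $\{F_{\eps_\mu}\le t\}$ belonging to different $\mu$ are interleaved. It follows that every inclusion between two of them is an equivariant homotopy equivalence. The set $Z_T$ is the intersection of a decreasing sequence of such sets, and the same holds at $T'$. Now (C1) gives the first claim.

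The critical circles are iterates of the $r$ orbits. Those labelled $(i,k)$ accumulate at unit vectors over $x_i$ in the kernel of $p-kT_iq$. This forces $f(x_i)>0$. At such a vector, the Hessian of $F_0$ along the fibre is a positive multiple of $p-kT_iq$. This form has index $2kT_if(x_i)+O(1)$ and nullity at most $2\ell$, and there are only $m$ further directions.
\end{proof}

\subsection{Defining the groups}\label{groups}

For $t>0$ let $n_t(x):=\#\{j:b_j(x)\ge t\}$. Given finitely many thresholds $t_1,\dots,t_s>0$, a \textbf{cell} is a level set of $(n_{t_1},\dots,n_{t_s})$. A locally closed union of cells is called \textbf{cellular}. For example, $M_\gamma$ is cellular. The following theorem is proved in Section \ref{pfslabs}.

\begin{thm}\label{slabs}
\textbf{\emph{(Acyclic slabs)}}
Let $0<a<a'$ with $[a,a')\cap\T=\emptyset$. Then $D\cap\{a\le f<a'\}$ is acyclic for every cellular set $D$.
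\end{thm}

The parts of $C_T^S$, $Z_T$ and $Y(T,T')$ over such a set are then acyclic as well. Indeed, add the numbers $k/T$ to the thresholds, and apply Lemma \ref{fibres} and the Thom isomorphism on each cell. By the Gysin sequence, any sphere bundle over such a set is also acyclic.

Fix $\tau\in\T$ and $\delta>0$ with $(\tau,\tau+\delta]\cap\T=\emptyset$. Put
\[
P=P_\tau:=\{\tau\le f<\tau+\delta\},\qquad\hh:=\Big\{\beta\in\R^\ell:\sum\beta_j=\tau\Big\}.
\]
For $\beta\in\hh$ define
\[
D_\beta:=M_\beta\cap P,\qquad K_\beta:=H_c^*(D_\beta),\qquad\Sigma_\tau:=\{\beta\in\hh:K_\beta\ne0\}.
\]
On $D_\beta$ we have $\beta_j\le b_j<\beta_j+\delta$ for all $j$. By Theorem \ref{slabs}, decreasing $\delta$ changes neither $K_\beta$ nor the cohomology of the above spaces over $D_\beta$. If $\beta\notin b(M)$, then $D_\beta$ is empty for small $\delta$. Hence $\Sigma_\tau\subset b(M)$. If $\beta=b(x)$, then $\nu^S(\cdot,T)$ is constant on $D_\beta$ for small $\delta$. Writing $\nu^S(\beta,T)$ for its value, we get
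\begin{equation}\label{stalk}
H_c^d(C_T^S|D_\beta)\cong K_\beta^{\,d-2\nu^S(\beta,T)}.
\end{equation}

For a space $Y$ over $M$ let
\[
\widehat Y:=\{(y,\beta)\in Y\times\hh:y\text{ lies over }D_\beta\}.
\]
The projection $\widehat Y\to Y|P$ is proper, and its fibres are simplices. Hence $H_c^*(\widehat Y)=H_c^*(Y|P)$. The other projection $\widehat Y\to\hh$ has fibres $Y|D_\beta$. We write $\widehat Y|\Delta$ for the part over $\Delta\subset\hh$. For $Y=M$, $Z_T$ or $Y(T,T')$, (C2) and \eqref{stalk} show that
\begin{equation}\label{support}
\widehat Y|\Delta\ \text{ is acyclic if $\Delta$ is locally closed and }\Delta\cap\Sigma_\tau=\emptyset .
\end{equation}
Finally, for every $\gamma\in\R^\ell$ the first projection induces an isomorphism
\begin{equation}\label{orthant}
H_c^*(M_\gamma\cap P)\cong H_c^*\big(\widehat M|\{\beta\ge\gamma\}\big).
\end{equation}
If $\sum\gamma_j\le\tau$, this holds because its fibres $\{\beta\in\hh:\gamma\le\beta\le b(x)\}$ are non-empty and convex. Otherwise both sides vanish, the left one by Theorem \ref{slabs}.

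The central result, proved in Section \ref{pffinite}, is the following.

\begin{thm}\label{finite}
\textbf{\emph{(Finite support)}}
For each $\tau\in\T$ the set $\Sigma_\tau$ is finite.
\end{thm}

\section{Proofs}

\subsection{The proof of Theorem \ref{slabs}}\label{pfslabs}

Assume first that $a'\notin\T$. For small $\theta>0$, the interval $I:=[a-\theta,a']$ misses $\T\cup\{0\}$. In this subsection put
\[
P:=\{a\le f<a'\},\qquad P_\theta:=\{a-\theta\le f<a'-\theta\},\qquad R:=\{a-\theta\le f<a'\}.
\]
For any space over $M$, let $\phi$ denote extension by zero from $P_\theta$ to $R$, followed by restriction to $P$. The time $T\notin\Lambda$ will be large, depending on $\theta$.

\medskip\noindent\textbf{Step 1.} \emph{We have $H_c^d(C_T)=0$ whenever $d/2T\in I$.}

Let $M_0:=\{f\ge(a-\theta)/2\}$. By Lemma \ref{fibres}, restriction to $M_0$ does not change the cohomology of $C_{T'}$ in these degrees, provided $T'=T+O(1)$.

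On $M_0$ the frequency $b_\ell$ is bounded below. So there is $c>0$ such that $\nu(x,t+c)>\nu(x,t)$ for all $x\in M_0$ and all $t$. The restriction from $C_{t+c}$ to $C_t$ then vanishes on the cohomology of each fibre over $M_0$, and hence raises the Leray filtration. This filtration has length $m+1$.

Choose $T'\notin\Lambda$ with $0\le T'-T-(m+1)c\le1$. We conclude that $H_c^d(C_{T'})\to H_c^d(C_T)$ is zero. This map is also onto, because the next term in the exact sequence is $H_c^d(Y(T,T'))$, which vanishes by Lemma \ref{windows}.

\medskip\noindent\textbf{Step 2.} \emph{Let $S$ be any set of modes, and let the circle $G_1$ rotate these modes with weight one. Then the map}
\[
\phi:H^*_{c,G_1}(C_T^S|P_\theta)\to H^*_{c,G_1}(C_T^S|P)
\]
\emph{is zero.}

Let a second circle $G_2$ rotate the remaining modes with weight one. Put $G:=G_1\times G_2$, and write $u_1,u_2$ for the generators of $H^*(BG)$. Set $d_-:=2Ta-2\ell$ and $d_+:=2T(a'-\theta)+m$. By Lemma \ref{fibres}:
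\begin{itemize}
\item the cohomology of $C_T|P_\theta$ lies in degrees $\le d_+$;
\item the cohomology of $C_T|P$ lies in degrees $\ge d_-$;
\item for $d_-\le d\le d_+$ we have $H_c^d(C_T|R)\cong H_c^d(C_T)$, and this vanishes by Step 1.
\end{itemize}
Filter $H^*_{c,G}$ by the fibre degree in the Serre spectral sequence over $BG$. A class over $P_\theta$ has fibre degree at most $d_+$. Its image over $R$ therefore has fibre degree less than $d_-$, and so its image over $P$ is zero. Thus $\phi=0$ on $H^*_{c,G}(C_T|P_\theta)$.

The complement of $C_T^S$ in $C_T$ maps to the projective bundle of the remaining modes, and $u_2$ is pulled back from there. Hence $u_2$ is nilpotent on this complement. After inverting $u_2$, the group $H^*_{c,G}(C_T|D)$ thus becomes $H^*_{c,G_1}(C_T^S|D)[u_2^{\pm1}]$, naturally in $D$. The claim follows.

\medskip\noindent\textbf{Step 3.} \emph{Choosing the modes.}

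Fix distinct thresholds $t_1,\dots,t_s$ and define
\[
w:=\sum_{i=1}^s(\ell+1)^i\,n_{t_i},\qquad w_\theta:=\sum_{i=1}^s(\ell+1)^i\,n_{t_i-\theta}.
\]
The level sets of $w$ are the cells. For an integer $c\ge1$, consider the open sets
\[
U_\theta:=\{w_\theta<c\}\subset U:=\{w<c\}.
\]
We claim that $\phi:H_c^*(U_\theta\cap P_\theta)\to H_c^*(U\cap P)$ is zero for all small $\theta$.

Let $J:=2m+1$. For each $i$ choose $J(\ell+1)^i$ integers $k$ with $t_i-\theta<k/T<t_i$, which is possible for large $T$. Let $S$ be the set of all these integers. Then
\[
Jw\le\nu^S(\cdot,T)\le Jw_\theta .
\]
Take $y\in H_c^d(U_\theta\cap P_\theta)$, where necessarily $d\le m$, and put $e:=J(c-1)+m$.

Over $U_\theta$ we have $\nu^S\le J(c-1)$. The circle $G_1$ acts freely on the complement of the zero section in $C_T^S|(U_\theta\cap P_\theta)$. By (C2), the quotient has no cohomology in degrees above $2J(c-1)-1+m<2e$. Hence $yu_1^e$ extends from the zero section to a class
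\[
\tilde y\in H^{d+2e}_{c,G_1}\big(C_T^S|(U_\theta\cap P_\theta)\big).
\]
By Step 2, the image of $\tilde y$ over $P$ is zero.

Outside $U$ we have $\nu^S\ge Jc$, so the cohomology there starts in degree $2Jc>d+2e$. Extension by zero from $U\cap P$ to $P$ is therefore injective in degree $d+2e$. So the image of $\tilde y$ over $U\cap P$ is already zero. Restricting to the zero section gives $\phi(y)u_1^e=0$, and hence $\phi(y)=0$.

\medskip\noindent\textbf{Step 4.} \emph{Conclusion.}

The group $H_c^*(U_\theta\cap P_\theta)$ is the cohomology of the compact set $\{f\ge a-\theta\}$ relative to the subset where $f\ge a'-\theta$ or $w_\theta\ge c$. As $\theta\downarrow0$ these pairs decrease to the corresponding pair for $U\cap P$. By (C1) and Step 3, $U\cap P$ is acyclic. If $a'\in\T$, the same follows from (C1) by approximating $a'$ from below.

Comparing $c$ with $c+1$, we see that each cell meets $P$ in an acyclic set. Filtering a cellular set by the closed sets $\{w\ge c\}$ finishes the proof. \qed

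\subsection{The proof of Theorem \ref{finite}}\label{pffinite}

We return to the notation of Section \ref{groups}. Until the last step, the coefficients are $\Z_2$. We write $G:=\Z_2\subset S^1$ and $H^*(BG)=\Z_2[u]$. The fixed set of $G$ in $V$ consists of the even modes.

\begin{lem}\label{count}
Only finitely many points of $\Sigma_\tau$ have a neighborhood in which $\Sigma_\tau$ is countable.
\end{lem}
\begin{proof}
For small $\theta$, the natural map $H_c^*(\{\tau-\theta\le f<\tau+\delta-\theta\})\to H_c^*(P)$ is an isomorphism by Theorem \ref{slabs}. It has finite rank by (C3). So $H_c^*(\widehat M)=H_c^*(P)$ is finite dimensional.

Given finitely many points as in the statement, surround them by disjoint closed balls in $\hh$ whose boundaries miss $\Sigma_\tau$. By (C2), $\widehat M$ has non-zero cohomology over each ball if the balls are small. By \eqref{support}, the sum of these groups is a direct summand of $H_c^*(\widehat M)$. This bounds the number of points.
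\end{proof}

Fix $\eta>0$ with $10\eta<\min T_i$ and $10\eta\max f<1$. Call a large number $A$ \textbf{recurrent} if $A\vartheta$ is close to an integer for every $\vartheta\in\Theta$. Here and below, ``close'' means up to an error as small as we please compared with $\eta$ and the other data fixed before $A$. For $\tau\in\T$, the number $A\tau$ is then close to an integer $d_\tau$.

\begin{lem}\label{doubling}
\textbf{\emph{(Doubling the period)}}
Let $A$ be recurrent, let $Y:=Y(2A-\eta,2A+\eta)$, and let $D=4d_\tau+O(1)$. Then every class in $H_c^D(Y)$ has a lift to $H^D_{c,G}(Y)$ whose restriction to $Y^G$ lies in
\[
\bigoplus_{a\ge D-2d_\tau}H_c^a(Y^G)\,u^{D-a}.
\]
\end{lem}
\begin{proof}
Use the function $F$ of Lemma \ref{windows}. The window contains exactly one multiple of each $T_i$. It is an even multiple, close to $2A$. So all critical circles of $F$ in the window are fixed by $G$.

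The numbers $2Ab_j(x_i)$ are close to even integers. Hence the Hessian of $F$ at the $i$th circle is non-degenerate in the odd modes, with index exactly $2d_{f(x_i)}$ there. Perturb $F$ slightly and $G$-invariantly, so that it becomes a Morse function on the fixed set. Non-degeneracy in the odd modes implies that all critical points in the window remain fixed. Each has index $a=2d_{\tau'}+O(1)$ inside the fixed set and normal index $2d_{\tau'}$, for some $\tau'\in\T$.

For large $A$, the ranges of degrees $a$ belonging to different $\tau'$ are far apart. Define $c(a):=2d_{\tau'}$ on the range belonging to $\tau'$. For a pair $X$ of regular sublevel sets in the window, $H^a(X^G)$ vanishes outside these ranges. Restriction followed by projection defines a map
\[
\rho:H_G^{D'}(X)\longrightarrow\bigoplus_{a+c(a)\le D'}H^a(X^G)\,u^{D'-a}
\]
in every degree $D'$. This map is natural. It commutes with connecting homomorphisms, because $c$ is constant on each range. For a single handle, restriction is multiplication by $u^{c(a)}$, so $\rho$ is an isomorphism. By the five lemma, $\rho$ is an isomorphism for the whole window, that is, for $Y$.

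In particular, restriction to $Y^G$ is injective. So multiplication by $u$ is injective on $H^*_{c,G}(Y)$, and by the Gysin sequence every class of $H_c^D(Y)$ has an equivariant lift $\tilde\xi$. The components of $\rho(\tilde\xi)$ with $a+c(a)<D$ have the form $u\rho(\zeta)$ for some $\zeta$ of degree $D-1$. The lift $\tilde\xi-u\zeta$ has no such components. Finally, if $a<D-2d_\tau$, then $a$ can only belong to a range with $\tau'\le\tau$. In that case $a+c(a)<D$.
\end{proof}

\begin{lem}\label{span}
The entries of every $\beta\in\Sigma_\tau$ lie in the rational span of $\Theta$.
\end{lem}
\begin{proof}
Suppose not. We will construct a class that contradicts Lemma \ref{doubling}.

\medskip\noindent\textbf{Step 1.} \emph{Choosing $\beta$.}

Among the offending points of $\Sigma_\tau$, choose $\beta$ so that the set $\{0,\beta_1,\dots,\beta_\ell\}$ is as large as possible. The points of $\Sigma_\tau$ for which this set is larger form a countable open subset of $\Sigma_\tau$. By Lemma \ref{count} they are finite in number. Hence, near $\beta$, the set $\Sigma_\tau$ lies in the affine subspace $\hh_0\subset\hh$ defined by those equations $\beta_i=\beta_j$ and $\beta_j=0$ which hold at $\beta$.

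Let $\beta_{(1)},\dots,\beta_{(s)}$ be the distinct positive entries of $\beta$. Let $n_\alpha$ be their multiplicities, and $n:=\sum n_\alpha$. Take $\delta$ small, and let $\Pi_1$ be a small compact neighborhood of $\beta$ in $\hh_0$. On $D_{\beta'}$, for $\beta'\in\Pi_1$, the eigenvalues of $B$ near $\beta_{(\alpha)}$ define a bundle $E_\alpha$ of rank $n_\alpha$. Let $M'$ be the fibre product of the sphere bundles of the $E_\alpha$. Its fibres have dimension $2n-s$.

Let $e$ be the top degree of $K_\beta$. Integration along the fibre gives an isomorphism $H_c^{e+2n-s}(M'|D_\beta)\cong K_\beta^e$. Choose a non-zero class $\kappa$ in this group. After shrinking $\Pi_1$, it extends to $\widehat{M'}|\Pi_1$.

\medskip\noindent\textbf{Step 2.} \emph{Choosing the time.}

Let $\Gamma\subset\R$ be the group generated by $\Theta$ and the $\beta_j$, and let $\Gamma_0$ be its intersection with the rational span of $\Theta$. Then $\Gamma/\Gamma_0$ is free, non-zero, and generated by the $\beta_j$. Choose a non-zero homomorphism $\Gamma/\Gamma_0\to\frac12\Z/\Z$. By Kronecker's theorem it can be approximated by $\gamma\mapsto A\gamma$, with $A$ arbitrarily large. Thus $A$ is recurrent, each $2A\beta_{(\alpha)}$ is close to an integer $k_\alpha$, and at least one $k_\alpha$ is odd.

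Put $T_\pm:=2A\pm\eta$, $Y:=Y(T_-,T_+)$ and $d:=d_\tau$. Then
\begin{equation}\label{sums}
\sum n_\alpha k_\alpha=2d,\qquad\sum n_\alpha\lfloor k_\alpha/2\rfloor\le d-1,\qquad T_-\tau<2d<T_+\tau<2d+\tfrac12 .
\end{equation}
Define
\[
\Pi_0:=\{\beta'\in\hh_0:|T_+\beta'_{(\alpha)}-k_\alpha|<\tfrac12\ \ \forall\alpha\},\qquad
\Delta_\pm:=\{\beta'\in\hh_0:T_\pm\beta'_{(\alpha)}\ge k_\alpha\ \ \forall\alpha\}.
\]
For large $A$ we have $\Pi_0\subset\Pi_1$. By \eqref{sums}, $\Delta_-$ is empty, while $\Delta_+$ is a compact subset of $\Pi_0$. It contains $\beta$.

\medskip\noindent\textbf{Step 3.} \emph{A class concentrated near $\beta$.}

Over a point $(x,\beta')\in\widehat M|\Pi_0$, let $N_\pm\subset V_x$ be the sum of the copies of $E_\alpha$ in the modes $k\le T_\pm\beta'_{(\alpha)}$, over all $\alpha$. These spaces contain all modes $k<k_\alpha$ of $E_\alpha$, and no mode $k>k_\alpha$. Their unit vectors form closed subsets
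\[
Z'_\pm\subset\widehat Z_{T_\pm}|\Pi_0 .
\]
These inclusions induce isomorphisms on $H_c^*$. By (C2), it suffices to check this over each $\beta'$. There we may decrease $\delta$, by Theorem \ref{slabs}, until $N_\pm$ is the non-positive eigenbundle of Lemma \ref{fibres}. Consequently
\[
H_c^*(Z'_+\setminus Z'_-)\cong H_c^*(\widehat Y|\Pi_0).
\]

Let $\mathcal O\subset Z'_+$ be the open set on which, for every $\alpha$, the component in the mode $k_\alpha$ of $E_\alpha$ is non-zero. It lies over $\Delta_+$. It misses $Z'_-$, because $\Delta_-=\emptyset$. Normalizing these components makes $\mathcal O$ a bundle over $\widehat{M'}|\Delta_+$, whose fibres are open cells of dimension $2(2d-n)+s-1$. The Thom isomorphism turns $\kappa$ into a class in $H_c^D(\mathcal O)$, where
\[
D:=e+4d-1 .
\]
Extend this class by zero to obtain a class on $\widehat Y|\Pi_0$. By \eqref{support} and Step 1, it extends uniquely over a small open set of $\hh$ that meets $\hh_0$ in $\Pi_0$. Extending by zero once more, we obtain
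\[
\xi\in H_c^D(\widehat Y)=H_c^D(Y|P).
\]

Over $\beta$, the space $Z'_+$ is a bundle $\mathcal S\to D_\beta$ of spheres of dimension $4d-1$. By construction, the image of $\xi$ in $H_c^D(\mathcal S)$ has the same fibre integral as $\kappa$. This is a \emph{non-zero} element of $K_\beta^e$.

\medskip\noindent\textbf{Step 4.} \emph{The contradiction.}

Choose $\theta>0$ with $\theta<\tau$ and $[\tau-\theta,\tau)\cap\T=\emptyset$, independently of $A$. By Lemma \ref{fibres} and Theorem \ref{slabs}:
\begin{itemize}
\item the cohomology of $Y|\{f<\tau\}$ lies in degrees $\le4A(\tau-\theta)+O(1)$;
\item the cohomology of $Y|\{f\ge\tau+\delta\}$ lies in degrees $\ge4A(\tau+\delta)-O(1)$;
\item the cohomology of $Y^G|\{f\ge\tau+\delta\}$ lies in degrees $\ge2A(\tau+\delta)-O(1)$.
\end{itemize}
Recall that $D=4A\tau+O(1)$ and that $A$ is large. By the first bound, the extension of $\xi$ by zero to $Y|\{f\ge\tau\}$ comes from a class on $Y$. Lift that class as in Lemma \ref{doubling}, and restrict the lift to $Y|\{f\ge\tau\}$. By the second bound, the result comes from a lift $\tilde\xi\in H^D_{c,G}(Y|P)$ of $\xi$. By the third bound, the restriction of $\tilde\xi$ to $Y^G|P$ still has no component in $H_c^a(Y^G|P)$ for
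\[
a<D-2d=e+2d-1.
\]

Now restrict to $D_\beta$. If $S$ is the set of even modes, then $\nu^S(\beta,T_\pm)\le d-1$ by \eqref{sums}. So \eqref{stalk} shows that $H_c^a(Y^G|D_\beta)=0$ for $a>e+2d-2$. Thus $\tilde\xi$ vanishes on $Y^G|D_\beta$, and its image in $H^D_{c,G}(\mathcal S)$ vanishes on $\mathcal S^G$.

This image therefore comes from the free part of $\mathcal S$, and is killed by a power of $u$. Its fibre integral lies in the free module $K_\beta[u]$, so it must be zero. But modulo $u$ this integral is the non-zero element found in Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
With $\Z_2$ coefficients, $\Sigma_\tau$ is countable by Lemma \ref{span}, and hence finite by Lemma \ref{count}. It remains to show that $K_\beta$ vanishes rationally at each $\beta$ outside this finite set.

For small $\theta>0$ put
\[
\gamma:=\beta-(\theta,\dots,\theta),\qquad D^\theta:=M_\gamma\cap\{f<\tau+\delta-\theta\}.
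\]
The simplex $\{\beta'\in\hh:\beta'\ge\gamma\}$ misses the finite set. So $D^\theta$ is acyclic over $\Z_2$, by \eqref{support}, \eqref{orthant} and Theorem \ref{slabs}. Hence $H_c^*(D^\theta;\Z)$ is divisible by $2$. Its image in $H_c^*(D_\beta;\Z)$ is finitely generated by (C3), and is therefore finite. By (C1), these images exhaust $H_c^*(D_\beta;\Z)$ as $\theta\to0$. So this group is torsion, and $H_c^*(D_\beta;\Q)=0$.
\end{proof}

\subsection{The proofs of the main results}

The coefficients are now rational. Put $\Sigma:=\bigcup_{\tau\in\T}\Sigma_\tau$. This is a finite subset of $b(M)$.

\begin{proof}[Proof of Theorem A]
If (i) fails, then (F) holds. By \eqref{support}, \eqref{orthant} and Theorem \ref{finite}, restriction to the fibres gives an isomorphism
\begin{equation}\label{sum}
H_c^*(M_\gamma\cap P_\tau)\cong\bigoplus_{\beta\in\Sigma_\tau,\ \beta\ge\gamma}K_\beta ,
\end{equation}
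compatible with increasing $\gamma$.

Let $\gamma\le\gamma'$ be as in the definition of finite determination. By \eqref{sum}, the set $M_\gamma\setminus M_{\gamma'}$ meets each $P_\tau$ in an acyclic set. Since $\gamma$ has a positive entry, $f$ is bounded away from zero on $M_\gamma$. The rest of $M_\gamma\setminus M_{\gamma'}$ is thus covered by finitely many slabs to which Theorem \ref{slabs} applies. So $M_\gamma\setminus M_{\gamma'}$ is acyclic, which proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary B]
Let $\beta\ne0$ be a maximal element of $b(M)$. Then $M_\beta$ is non-empty, whereas $M_{\beta+(1,\dots,1)}$ is empty. By Theorem A, some element of $\Sigma$ is $\ge\beta$. By maximality it equals $\beta$. So there are finitely many maximal elements.

Suppose that $b(x)=\beta$ is maximal and that $y$ is close to $x$. By compactness, $b(y)$ lies below some maximal element. This can only be $\beta$, because $\beta$ lies below none of the finitely many others. Hence $b(y)\le b(x)$.

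In cases (a) and (b), the function $\sum b_j^2$, respectively $\prod b_j>0$, is constant. So every element of $b(M)$ is maximal. If (i) fails, the connected set $b(M)$ is then finite, and $b$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose the theorem is false. Then there are $\eps_\mu\to0$ such that $N(\eps_\mu,\mu)<n\,\SB(M)$, and such that all closed orbits of period at most $\mu$ on these levels are non-degenerate. So (F) holds with $r<n\,\SB(M)$.

Since $f>0$, the manifold $M$ is covered by the sets $P_\tau$ and finitely many acyclic slabs. By \eqref{sum} with $\gamma=0$,
\[
\SB(M)\le\sum_{\beta\in\Sigma}\dim K_\beta .
\]

Choose a large recurrent $A$ such that, in addition, $A\beta_j$ is close to an integer for every $\beta\in\Sigma$ and every $j$. Put $Y:=Y(A-\eta,A+\eta)$. By Lemma \ref{windows}, the window contains at most $r$ critical circles. Each is non-degenerate and has finite isotropy, so it contributes at most one dimension to rational equivariant cohomology. Hence
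\[
\dim H^*_{c,S^1}(Y)\le r .
\]

On the other hand, let $\beta\in\Sigma_\tau$ have $n_\beta\ge n$ positive entries. Each of them contributes exactly one new mode between the times $A-\eta$ and $A+\eta$. Take $\delta$ small. By Lemma \ref{fibres}, over $D_\beta$ the pair $(Z_{A+\eta},Z_{A-\eta})$ has the equivariant cohomology of the pair of sphere bundles of $N'\oplus E'$ and $N'$. Here $N'$ has rank $d_\tau-n_\beta$, the bundle $E'$ has rank $n_\beta$, and all weights are positive.

The difference of these sphere bundles is a complex vector bundle over the sphere bundle of $E'$. The equivariant Euler class of $E'$ is a polynomial of degree $n_\beta$ in the generator of $H^2(BS^1)$, with non-zero rational leading coefficient. By the Thom and Gysin sequences,
\[
\dim H^*_{c,S^1}(Y|D_\beta)=n_\beta\dim K_\beta ,
\]
and this cohomology lies in degrees $2A\tau+O(1)$.

By \eqref{support}, $H^*_{c,S^1}(Y|P_\tau)$ is the direct sum of these groups over $\beta\in\Sigma_\tau$. The space $Y$ is acyclic over the remaining slabs. For large $A$, the degrees belonging to different $\tau$ are far apart, so all connecting homomorphisms between the slabs vanish. Therefore
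\[
r\ge\dim H^*_{c,S^1}(Y)=\sum_{\beta\in\Sigma}n_\beta\dim K_\beta\ge n\,\SB(M),
\]
a contradiction.
\end{proof}

\appendix
\section{The finite dimensional reduction}

Here we prove Proposition \ref{reduction}. Choose a complement $\mathcal N$ of $TM$ in $TW|_M$, with projection $\Pi$. Give $\mathcal N$ the metric for which $d^2H(\zeta,\zeta)=|\Pi\zeta|^2$, so that $E=\mathcal N\otimes\mathbb C$.

Moser's argument with parameters provides Darboux charts $\Psi_x$, defined near $0\in T_xW$ and smooth in $x\in M$, with $\Psi_x(0)=x$ and $d\Psi_x(0)=\mathrm{id}$. The function
\[
h_\eps(x,\zeta):=\eps^{-2}H(\Psi_x(\eps\zeta))
\]
is smooth in all variables up to $\eps=0$ for bounded $\zeta$, and $h_0=\frac12|\Pi\zeta|^2$.

Consider the Hilbert bundle over $M$ of $W^{1,2}$ loops $\zeta:\R/\Z\to T_xW$ whose mean $\zeta_0$ lies in $\mathcal N_x$. By the inverse function theorem, $(x,\zeta)\mapsto\Psi_x\circ\zeta$ parametrizes, equivariantly, a neighborhood of the constant loops $M$ in the loop space of $W$. In these coordinates, a small disc bounded by the loop has symplectic area $\frac12\int\omega(\zeta,\dot\zeta)$.

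Introduce an auxiliary loop $z\in L^2(\R/\Z,\mathcal N_x)$ and define
\[
\mathcal A_\eps(x,\zeta,z,T):=T+\frac12\int\omega(\zeta,\dot\zeta)-T\int h_\eps(x,\zeta)+\frac1{2T}\int|z-T\Pi\zeta|^2 .
\]
Without the last term, this is the rescaled free period action functional. So $(x,\zeta,z,T)$ is critical exactly when $z=T\Pi\zeta$ and $\Psi_x(\eps\zeta)$ is a closed orbit of period $T$ on $H=\eps^2$, reparametrized by $\R/\Z$. Non-degenerate orbits give non-degenerate critical circles. At $\eps=0$ we have
\[
\mathcal A_0=T+\frac12\int\omega(\zeta,\dot\zeta)-\int\langle z,\Pi\zeta\rangle+\frac1{2T}\int|z|^2 .
\]
Expand
\[
z=z_0+\sum_{k\ge1}\sqrt k\,\big(v_ke^{2\pi ikt}+\bar v_ke^{-2\pi ikt}\big),\qquad v_k\in E_x,
\]
and write $(v_1,\dots,v_K)=\varrho w$ with $\varrho>0$ and $|w|=1$. Take $K>T_*\max b_\ell$. Fix $(x,w)$ with $q(w)>0$ and $F_0(w)\le T_*$. We eliminate the other variables in three steps.
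\begin{enumerate}
\item As a function of $\zeta-\zeta_0$, the functional $\mathcal A_0$ is a non-degenerate quadratic form plus a linear term. Its critical point satisfies $\Pi\dot\zeta=L(z-z_0)$. Substituting leaves
\[
T+\sum_{k\ge1}\Big(\frac kT|v_k|^2-\langle Bv_k,v_k\rangle\Big)+\frac{|z_0|^2}{2T}-\langle z_0,\zeta_0\rangle .
\]
\item For $T\le T_*$, this is a non-degenerate quadratic form in $(z_0,\zeta_0)$ and the modes $k>K$. Setting these variables to zero leaves
\[
T+\varrho^2\big(p(w)/T-q(w)\big).
\]
\item This function of $(\varrho,T)$ has a non-degenerate critical point at $T=F_0(w)$, $\varrho=T/\sqrt{p(w)}$. The critical value is $F_0(w)$.
\end{enumerate}
Thus $\mathcal A_0$ has a non-degenerate critical point with respect to all variables other than $(x,w)$.

In local trivializations, the $L^2$ gradient of $\mathcal A_\eps$ in these variables is a smooth map, with $\zeta\in W^{1,2}$ and values in $L^2$. The three steps show that its derivative at this critical point is an isomorphism. By the implicit function theorem, the critical point continues uniquely and smoothly to small $\eps$, uniformly over the compact set $\{F_0\le T_*\}$.

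Let $F_\eps(x,w)$ be the value of $\mathcal A_\eps$ at the continued point. Then $F_\eps\to F_0$ smoothly, and $F_\eps$ is $S^1$-invariant by uniqueness. Its critical points are critical points of $\mathcal A_\eps$ with the same nullity. The corresponding orbit has period $F_0(w)+o(1)$ and lies within $O(\eps)$ of $x$. Finally, $(x,w)$ is recovered equivariantly from the orbit through $z=T\Pi\zeta$. This gives injectivity, as well as the statement about double covers. \qed

\end{document}
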